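# An exact formula for the two-point Green's function of chordal SLE

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $0<\kappa<8$ we compute the Green's function of chordal SLE$_\kappa$ at two interior points, both with and without a prescribed order of visits. The answer is an absolutely convergent contour integral of conformal blocks against an explicit product of Gamma functions. Like the classical one-point formula, it holds up to a single constant depending on $\kappa$. As consequences we obtain the short-distance expansion, which contains logarithms, and the exact asymptotics of the probability that two nearby points are visited in a given order.

## 1. Introduction

Let $\gamma$ be chordal SLE$_\kappa$ in $\mathbb H$ from $0$ to $\infty$, with $0<\kappa<8$, and let $d=1+\kappa/8$. Its Green's functions are
$$G(z)=\lim_{r\to0}r^{d-2}\,\mathbb P[\operatorname{dist}(z,\gamma)\le r],$$
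$$G(z,w)=\lim_{r,r'\to0}(rr')^{d-2}\,\mathbb P[\operatorname{dist}(z,\gamma)\le r,\ \operatorname{dist}(w,\gamma)\le r'].$$
The ordered function $\widehat G(z,w)$ is defined by also requiring that the disc around $z$ be reached first. Thus $G(z,w)=\widehat G(z,w)+\widehat G(w,z)$.

### 1.1 Previous results

The one-point function is
$$G(z)=\hat c\,(\operatorname{Im}z)^{d-2}(\sin\arg z)^{8/\kappa-1},$$
with an unknown constant $\hat c$ [RS, LR1]. Lawler and Werness [LW] and Lawler and Rezaei [LR1] proved that the two-point function exists, and [LR2] estimated it up to constants. Rezaei and Zhan [RZ] proved existence and up-to-constant bounds for any number of points. They name the absence of a formula for the two-point function as the difficulty in their proof. For points on the boundary, integral formulas are given in [JJK].

There has been much recent work on correlation functions of critical loop ensembles.

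- The three-point constant for points on one loop was computed using Liouville quantum gravity [ACSW]. A general formula, including spins, was conjectured in [JNRR]; see also [1].
- Conformal block expansions have been proposed or derived for two-point functions in the disc and four-point functions on the sphere [DJNS, 2, 3]; see also [4].

Those functions depend on at most one cross-ratio. The chordal two-point function also involves the endpoints of the curve and has three real moduli. I know of no earlier formula for it at general $\kappa$. Nothing from this work on loop ensembles is used in the proofs below.

### 1.2 The formula

Put
$$k=4/\kappa,\qquad \nu=k-\tfrac12>0,\qquad g=\nu(\nu+1),$$
so that $2-d=\nu/k$. For $t>0$ let $q=e^{-2t}$, and let $\theta_2,\theta_3,\theta_4$ be the Jacobi theta constants with nome $q$. Write
$$\theta(x)=\theta_1(x/2,q),\qquad \vartheta(x)=\theta_4(x/2,q)=\sum_{n\in\mathbb Z}(-1)^nq^{n^2}e^{inx},$$
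$$\zeta=\theta'/\theta,\qquad \wp=-\zeta',\qquad \eta=\vartheta'/\vartheta,\qquad W=\eta'=2\sum_{j\ge1}\frac{jq^j}{1-q^{2j}}\cos jx .$$

**Coordinates.** For distinct $z,w\in\mathbb H$, define $q$ by
$$\rho:=\frac{|z-w|}{|z-\bar w|}=\frac{\theta_2^2}{\theta_3^2}.$$
Let $m_0$ be the endpoint of the hyperbolic ray from $w$ through $z$. The function
$$x(m)=\frac{|z-\bar w|}{\theta_3^2}\int_{m_0}^m\frac{dm'}{|m'-z|\,|m'-w|}$$
identifies $\mathbb R\cup\{\infty\}$ with $\mathbb R/2\pi\mathbb Z$. Choose $x_1=x(0)$ and $x_2=x(\infty)$ with $0<x_2-x_1<2\pi$, and set
$$u=x_1+x_2\in\mathbb R/4\pi\mathbb Z,\qquad v=x_2-x_1\in(0,2\pi).$$
Then $(u,v,t)$ are coordinates for $(z,w)$ modulo scaling. Exchanging $z$ and $w$ adds $2\pi$ to $u$.

**Blocks.** Consider the equations
$$\partial_u\partial_vY=g\,[W(u-v)-W(u+v)]\,Y,\tag{A}$$
$$\tfrac k2\partial_tY=\big[\partial_u^2+\partial_v^2+2k\eta(u)\partial_u+2k\zeta(v)\partial_v+2gW(u+v)+2gW(u-v)\big]Y.\tag{B}$$
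For $s\in\mathbb C\setminus\mathbb R$ they have a unique solution of the form
$$Y_s=q^{s^2/4k}\,e^{is(u-\pi)/2}\Big(1+\sum_{n\ge1}q^n\,Y_{s,n}(u,v)\Big),$$
where the $Y_{s,n}$ are trigonometric polynomials. Their coefficients are rational in $s$ and $k$ and are given by an explicit recursion. The series converges for every $q<1$ (Lemma 5). For example,
$$Y_{s,1}=\sum_\pm e^{\pm i(u-\pi)}\left[\frac{4g\mp ks-4g/(2\pm s)}{1\pm s-k}-\frac{4g(1+\cos v)}{2\pm s}\right].\tag{1.1}$$

**Structure constants.** Define
$$A(s)=\frac{2^{-s}\,\Gamma(s+k+1)\,\Gamma(\frac s2+k+1)}{\Gamma(\frac s2+k+\frac12)^2\,\Gamma(\frac s2+2k+\frac12)},\qquad 
C(s)=\prod_{n\ge0}\frac{A(2nk+s)\,A(2nk-s)}{A(2nk)^2}.$$
Finally, let
$$\mathfrak n(t)=(\theta_2\theta_3\theta_4^{2\nu})^{2\nu/k},\qquad 
\Pi(z,w)=\frac{(\operatorname{Im}z\operatorname{Im}w)^{d-2}(\sin\arg z\,\sin\arg w)^{\nu}}{\mathfrak n(t)}.$$
For any $b>0$, let $\mathcal L$ consist of the line $\operatorname{Im}s=-b$ oriented rightwards and the line $\operatorname{Im}s=b$ oriented leftwards.

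**Theorem 1.** For each $0<\kappa<8$ there is $K_\kappa>0$ such that, for all distinct $z,w\in\mathbb H$,
$$\widehat G(z,w)=K_\kappa\,\Pi(z,w)\,\frac1{2i}\int_{\mathcal L}C(s)\,Y_s(u,v,t)\cot(\pi s)\,ds,$$
$$G(z,w)=K_\kappa\,\Pi(z,w)\,\frac1{2i}\int_{\mathcal L}C(s)\,Y_s(u,v,t)\cot\frac{\pi s}2\,ds .$$
Both integrals converge absolutely. The ratio $K_\kappa/\hat c^2$ is fixed by $G(i,iy)\sim\hat c^2y^{d-2}$ as $y\to\infty$.

I do not evaluate $K_\kappa/\hat c^2$ in closed form. The constant cancels in $\widehat G/G$, which is the probability that SLE conditioned to visit both points visits $z$ first.

**Corollary 2.** As $w\to z$,
$$\frac{\widehat G(z,w)}{G(z,w)}=\frac12+C(1)\Big(\frac{|w-z|}{8\operatorname{Im}z}\Big)^{\kappa/8}\Big(\cos\arg\frac{w-z}{z}+o(1)\Big).$$
Both integrals in Theorem 1 have asymptotic expansions to all orders as $q\to0$, obtained by taking residues term by term. For irrational $\kappa$, the poles at $s=\pm2$ contribute to $G/(K_\kappa\Pi)$ the logarithmic term
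$$\frac{16g}{k}\,C(2)\Big(\cos v+\frac k{k+1}\Big)q^{1+\kappa/4}\log q,\qquad C(2)\ne0 .$$

In terms of the Barnes double Gamma function with $\beta=\sqrt k$,
$$C(s)\propto16^{s^2/4k}\prod_\pm\frac{\Gamma_\beta(\beta+\frac{1\pm s}\beta)}{\Gamma_\beta(\beta+\frac{1\pm s}{2\beta})^3\,\Gamma_\beta(2\beta+\frac{1\pm s}{2\beta})}.$$
The denominator factors give exactly the constant $C_{(1,0)(1,0)(1,s)}$ conjectured in [JNRR] for three two-leg fields, one of which has spin $s$.

### 1.3 Method

In the coordinates above, $\widehat G$ solves a heat equation whose potential develops deep wells as $t\to0$. The known upper bound on $G$ forces this solution to emerge from the ground state of the deepest well (§4). Its coefficients in the blocks are then asymptotic coefficients of dual series (§5). We prove a functional equation and a growth bound for these coefficients, and the two together determine them (§6).

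Several ideas come from elsewhere. Elliptic coordinates for null-vector equations appear in [FLNO]. Shift equations for structure constants go back to Teschner [Te], and complex spins are advocated in [5]. The contour off the real axis follows [RSa]. Continuing Pieri formulas in the spectral parameter is a known device; see [Ch].

## 2. Preliminaries

### 2.1 Results on SLE

Put $R(z,w)=\widehat G(z,w)/(G(z)G(w))$. Call $z,w$ *separated* if their arguments lie in a fixed compact subset of $(0,\pi)$ and $|w|/|z|\notin[\frac12,2]$.

Let $\mathbb E_z^*$ denote expectation for two-sided radial SLE through $z$, stopped at the time $T$ when it reaches $z$. Let $G_T$ be the one-point function of the remaining domain $D_T$, extended by zero. We use the following results.

**(S1)** [RZ, Theorems 4.1, 4.2, Corollary 4.4]. We have $\widehat G(z,w)=G(z)\mathbb E_z^*[G_T(w)]$. This function is continuous. Evaluated covariantly in the slit domain, it is a local martingale for SLE. On separated pairs, $R$ is equicontinuous in $\arg z$ and $\arg w$.

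**(S2)** [LR2], [RZ, Theorem 1.1]. For $\rho\ge\rho_0>0$,
$$R(z,w)\le C_{\rho_0}\big(\max(|z|,|w|)/|z-w|\big)^{2\nu}.$$

**(S3)** [RZ, Lemma 5.1]. There is $c>0$ such that, for separated pairs,
$$\mathbb E_z^*\big[G_T(w);\ \operatorname{dist}(w,\partial D_T)\le\varepsilon|w|\big]\le C\varepsilon^c\,G(w).$$

**(S4)** $\widehat G$ is unchanged if both the two points and the two endpoints of the curve are exchanged.

To see (S4), recall from [Z2] that a point sampled from the natural parametrization has intensity $G(z)$, and that given this point the curve is two-sided radial SLE. By (S1), $\widehat G$ is therefore the intensity of chronologically ordered pairs of such points. The natural parametrization is Minkowski content [LR1], and SLE is reversible [Z1, MS]. This gives (S4).

### 2.2 Theta functions

We use the following classical identities, with $\omega=\pi/4t$:
$$\partial_t\theta=2\theta'',\qquad\partial_t\vartheta=2\vartheta'',\qquad\zeta(x\pm2it)=\eta(x)\mp\tfrac i2,\tag{2.1}$$
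$$[\eta(u)+\zeta(v)-\eta(u+v)]^2=\wp(v)-W(u)-W(u+v)+c(t),\tag{2.2}$$
$$\partial_t\log(\theta_2\theta_3\theta_4^{-2})=-\tfrac12(\theta_2^4+\theta_3^4),\tag{2.3}$$
$$W(x)=-\frac\omega\pi+\sum_{j\in\mathbb Z}\frac{\omega^2}{\cosh^2\omega(x-2\pi j)},\qquad
\wp(x)=\frac\omega\pi+\sum_{j\in\mathbb Z}\frac{\omega^2}{\sinh^2\omega(x-2\pi j)}.\tag{2.4}$$

As $t\to0$, we have $\theta_2\sim\theta_3\sim\sqrt{2\omega}$ and $\theta_4\sim2\sqrt{2\omega}\,e^{-\pi^2/8t}$. On the real line $|\theta|,|\vartheta|\le\theta_3$. Both functions are asymptotic to $\theta_3$ at points $\pi+O(t)$.

The function $\xi(m)=x(m)-it$ is an elliptic integral. Its inverse $m(\xi)$ is an even elliptic function of degree two, with periods $2\pi$ and $4it$. It satisfies $m(0)=z$ and $m(\pi)=w$.

## 3. The differential equations and the blocks

**Lemma 3.** The function $\widehat Y=\widehat G/\Pi$ is smooth and solves (B).

*Proof.* Let $z,w$ follow the Loewner flow driven by $b=\sqrt\kappa B_\tau$. Write
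$$1/(z-b)=Q_z-iP_z,\qquad S_z=\sin\arg(z-b),$$
and let $\Upsilon_z$ be half the conformal radius of the slit domain at the original point. Itô's formula gives
$$d\log\Upsilon_z=-4P_z^2\,d\tau,\qquad d\log S_z=\sqrt\kappa\,Q_z\,dB-\kappa(\nu Q_z^2+\tfrac12P_z^2)\,d\tau .$$
Hence $N=(\Upsilon_z\Upsilon_w)^{d-2}(S_zS_w)^\nu$ satisfies
$$\frac{dN}N=\sqrt\kappa\,\nu(Q_z+Q_w)\,dB+\frac\kappa2\big[\nu(P_z^2+P_w^2)-\nu^2(Q_z-Q_w)^2\big]d\tau.\tag{3.1}$$
The local martingale in (S1) is $N\widehat Y/\mathfrak n$.

Write $x',x''$ for the derivatives of $x$ at $b$, so that $x''/x'=Q_z+Q_w$. Change time by $dr=2x'^2d\tau$. In the coordinate $\xi$, the Loewner vector field is odd and $2\pi$-periodic, and it changes by a constant under $\xi\mapsto\xi+4it$. Its only poles are simple poles of residue one at $\pm\xi_1$, where $\xi_j=x_j-it$. It is therefore $\zeta(\xi-\xi_1)+\zeta(\xi+\xi_1)$.

Evaluating this field on the boundary, and expanding at $\xi_1$, gives
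$$dt=-\tfrac12dr,\qquad dx_2=(\eta(u)+\zeta(v))\,dr,$$
$$dx_1=\sqrt\kappa\,x'dB+(\tfrac\kappa2-3)x''d\tau+\eta(2x_1)\,dr .$$
The covariation with $N$ adds $\kappa\nu x''d\tau$ to the drift of $x_1$, and $\frac\kappa2-3+\kappa\nu=1$. Since
$$m'(\xi)\propto\frac{\theta(2\xi)}{\theta(\xi-\xi_2)^2\theta(\xi+\xi_2)^2},$$
we have $x''/2x'^2=\eta(u)-\zeta(v)-\eta(2x_1)$. The resulting drift of $x_1$ is $(\eta(u)-\zeta(v))\,dr$.

It remains to express the drift in (3.1). Directly from the definitions,
$$P_z^2+P_w^2+(Q_z-Q_w)^2=\tfrac12(\theta_2^4+\theta_3^4)\,x'^2 .$$
The function $(Q_z-Q_w)/x'$ is odd and elliptic in $\xi_1$. It has simple poles of residue $\pm1$ at the four half-periods, and it vanishes at $x_1=0$ by symmetry. Its square is therefore $4W(0)-4W(2x_1)$. By (2.1) and (2.3), the drift in (3.1) equals
$$k^{-1}\big[4gW(2x_1)-\tfrac k2\partial_t\log\mathfrak n\big]dr .$$

A continuous martingale observable solves its Kolmogorov equation in the sense of distributions. We obtain, for $j=1$,
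$$\tfrac k2\partial_t\widehat Y=\big[L_j+2k\eta(u)\partial_u+2k\zeta(v)\partial_v\big]\widehat Y,\qquad L_j=\partial_{x_j}^2+4gW(2x_j).\tag{3.2}$$
By (S4), the same holds for $j=2$. The average of the two equations is (B). This equation is parabolic, so $\widehat Y$ is smooth. ∎

Equation (A) is $L_1Y=L_2Y$. Say that a function has *class $s$* if $f(u+2\pi)=e^{i\pi s}f(u)$. For $s\notin2\mathbb Z$, the operator $\partial_u$ has a bounded inverse $J$ on this class.

**Lemma 4.** Let $s\notin2\mathbb Z$. Every smooth $y(u,t)$ of class $s$ extends uniquely to a class-$s$ solution $Y$ of (A) with $Y(u,\pi,t)=y(u,t)$. The extension is smooth for all real $v$. It solves (B) if and only if
$$\tfrac k2\partial_ty=y''+2k\eta(u)y'+4gW(u+\pi)y-2gJ[W'(u+\pi)y].\tag{3.3}$$

*Proof.* Put $W_\pm=W(u\pm v)$. Equation (A) is the linear ordinary differential equation
$$\partial_vY=gJ[(W_--W_+)Y],\tag{3.4}$$
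whose coefficient is bounded on every Sobolev space. This gives existence, uniqueness and smoothness. It also shows that, at $v=\pi$, we have $Y_v=0$ and $Y_{vv}=-2gJ[W'(u+\pi)y]$. Thus (3.3) is the restriction of (B) to $v=\pi$.

For the converse, put
$$D=\partial_u\partial_v-g(W_--W_+),\qquad \mathcal T=\tfrac14\partial_t-\eta(u)\partial_u-\zeta(v)\partial_v .$$
Then (B) reads $\frac12(L_1+L_2)Y=2k\mathcal TY$, and $D=\frac14(L_2-L_1)$ commutes with $L_1+L_2$.

By (2.1), $\frac14\partial_tW=\frac12W''+W^2+\eta W'$. Applying $\partial_u\partial_v$ to (2.2), and then replacing $v$ by $-v$, gives
$$\mathcal TW_\pm=(\eta'(u)+\zeta'(v))W_\pm-\eta'(u)\zeta'(v).$$
It follows that $D\mathcal T=(\mathcal T-\eta'(u)-\zeta'(v))D$. So if $Y$ solves (A), its defect in (B) also solves (A). If the defect vanishes at $v=\pi$, it vanishes everywhere by (3.4). ∎

Write $e_s=e^{is(u-\pi)/2}$. The *Wiener norm* of $\sum_lc_le_{s+2l}$ is $\sum_l|c_l|$.

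**Lemma 5.** The series $Y_s$ exists and is unique. For every $r<1$ and $b>0$, the sum $\sum_nr^n\sup_v\|Y_{s,n}(\cdot,v)\|$ of Wiener norms is bounded uniformly on $|\operatorname{Im}s|\ge b$.

*Proof.* Substituting $y=q^{s^2/4k}\sum_ly_l(q)e_{s+2l}$ in (3.3) gives
$$[l(s+l)-kq\partial_q]\,y_l=\sum_{j\ne0}\frac{q^j}{1-q^{2j}}\Big[(-1)^jk(s+2l-2j)+4gj-\frac{4gj^2}{s+2l}\Big]y_{l-j}.$$
With $y_l(0)=\delta_{l0}$, this determines the power series $y_l$ order by order. Equation (3.4) then determines $Y_s$. All poles of the coefficients in $s$ are real.

For convergence, put $f=\vartheta(u)^ky$. Then $-kq\partial_qf=f''+\mathcal V(q)f$, where
$$\mathcal V(q)=k(k-1)W(u)+4gW(u+\pi)-2g\,\vartheta^kJ\,W'(u+\pi)\vartheta^{-k}=\sum_{n\ge1}q^n\mathcal V_n .$$
The product formula for $\vartheta$ shows that $\mathcal V$ is holomorphic in $|q|<1$. Since $\|J\|\le2/b$, we have $\sum r^n\|\mathcal V_n\|\le M=M(r,b)$.

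The coefficients of $q^{-s^2/4k}f$ satisfy $f_n=R_n\sum_j\mathcal V_jf_{n-j}$, where $R_n$ is the Fourier multiplier $(l(s+l)-kn)^{-1}$. We always have $\|R_n\|\le\max(1/b,1/k)$. Moreover, $\|R_n\|\le1/(2M)$ for all but at most $(4M/b+1)(4M/k+1)$ values of $n$.

Iterate the recursion. Each index $n$ occurs at most once in each resulting product. So the terms with $p$ factors contribute $O(2^{-p})$ to $\sum r^n\|f_n\|$, uniformly in $s$.

Finally, multiplication by $\vartheta^{-k}$ and the solution operator of (3.4) are holomorphic in $|q|<1$, with bounds uniform on $|\operatorname{Im}s|\ge b$. ∎

## 4. The heat equation as $t\to0$

By (2.1), the substitution $\Psi=(\vartheta(u)\theta(v))^kY$ turns (B) into the *forward equation*
$$\tfrac k2\partial_t\Psi=H_t\Psi,\qquad H_t=\Delta+V_t,$$
$$V_t=k(k-1)(W(u)-\wp(v))+2gW(u+v)+2gW(u-v).$$
The *backward equation* is $-\frac k2\partial_t\Phi=H_t\Phi$.

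From now on, norms and integrals are over $\Omega=(0,2\pi)^2$, and $\|\cdot\|$ is the $L^2$ norm. Since $k(k-1)>-1/4$, Hardy's inequality shows that the form
$$\mathcal Q_t(f)=\int-|\nabla f|^2+V_t|f|^2$$
is closed on the $H^1$ functions vanishing at $v=0,2\pi$. Solutions are always understood in this space.

The potential is $V_\infty=-\frac14k(k-1)\csc^2(v/2)$ plus a bounded function holomorphic in $|q|<1$. Both Cauchy problems are therefore well posed. The forward propagator $\mathcal U_s(t,t')$ on class $s$ is entire and $2$-periodic in $s$, and analytic in $t>t'$. If $\Psi$ is a forward solution of class $s$ and $\Phi$ is a backward solution of class $-s$, then $\int\Psi\Phi$ is constant.

Near $(\pi,\pi)$, use the variables $X=\omega(u-\pi)$ and $Z=\omega(v-\pi)$. By (2.4), the model operator there is
$$\mathsf L=\Delta+2g\operatorname{sech}^2(X+Z)+2g\operatorname{sech}^2(X-Z).$$
It separates into two Pöschl–Teller operators. Its top eigenvalue $4\nu^2$ is simple and isolated, with normalized eigenfunction
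$$\phi(X,Z)=c\,[\cosh(X+Z)\cosh(X-Z)]^{-\nu}.$$

Let $\phi_t(u,v)$ be $\omega\phi(X,Z)$, multiplied by a fixed cutoff equal to one near $(\pi,\pi)$ and then normalized. Changing the cutoff has an exponentially small effect, so its support may be taken as small as needed. Put
$$E(t)=4\nu^2\omega^2-\frac{2\omega}\pi(k(k-1)+2g),\qquad a(t)=t^{k-1+2g/k}e^{\pi^2\nu^2/2kt}.$$
Then
$$-\tfrac k2a'=Ea,\qquad\|(H_t-E)\phi_t\|=O(e^{-c/t}),\qquad\|\partial_t\phi_t\|=O(1/t).\tag{4.1}$$
The estimates in the next two lemmas are locally uniform in $k$.

**Lemma 6.** Fix a small disc whose closure meets only those sides and diagonals of $\Omega$, extended periodically in $u$, that pass through its centre. There is $\delta>0$ such that, for small $t$ and $f$ supported in the disc with $\|f\|=1$, the quantity $\mathcal Q_t(f)$ is at most:

1. $E+O(1)-\delta\omega^2(1-|\int f\phi_t|^2)$, if the centre is $(\pi,\pi)$;
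2. $(4\nu^2-\delta)\omega^2$, if the centre has $u\in2\pi\mathbb Z$;
3. $2\nu^2\omega^2+O(\omega)$, if the centre is any other point of a diagonal;
4. $O(\omega)$ otherwise.

Consequently, after decreasing $\delta$, every $f$ of real class with $\int f\phi_t=0$ satisfies
$$\mathcal Q_t(f)\le(E-\delta\omega^2)\|f\|^2.\tag{4.2}$$

*Proof.* Use (2.4) and rescale by $\omega$. Case 1 is the spectral gap of $\mathsf L$. Case 3 has only one Pöschl–Teller well. Case 4 follows from Hardy's inequality. In case 2 away from the corners, the model potential is $k(k-1)\operatorname{sech}^2X$, and the top of the spectrum is $(k-1)_+^2<4\nu^2$.

At a corner, the model operator is
$$\mathsf L'=\mathsf L+k(k-1)(\operatorname{sech}^2X-\operatorname{csch}^2Z)\qquad\text{on }Z>0 .$$
If $k>1$, the positive function $(\cosh X\sinh Z)^k\phi$ solves the eigenvalue equation with eigenvalue $4\nu^2-2k(k-1)$. By the ground-state representation, this number bounds the spectrum from above.

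If $k\le1$, the positive function $f=(\tanh Z)^k\phi$ satisfies
$$\mathsf L'f\le(4\nu^2-k(k+1)\operatorname{sech}^2Z)f .$$
So there is no eigenvalue at or above $4\nu^2$. Localization at infinity bounds the essential spectrum by $2\nu^2$. The top of the spectrum is again strictly below $4\nu^2$.

For (4.2), take a fixed finite partition $\sum\beta_i^2=1$ subordinate to such discs, and use the localization formula $\mathcal Q_t(f)=\sum\mathcal Q_t(\beta_if)+O(1)\|f\|^2$. ∎

Let $\chi$ be smooth and real, with $\chi(u+2\pi,v)=\chi(u,v)+\pi$. Let $\Phi$ be a backward solution of class $s$, and put $\mu=\operatorname{Im}s$. Then $f=e^{\mu\chi}\Phi$ has real class, and
$$-\tfrac k4\partial_t\|f\|^2=\mathcal Q_t(f)+\mu^2\int|\nabla\chi|^2|f|^2.\tag{4.3}$$

**Lemma 7.** For each backward solution $\Phi$ of class $s$ on $(0,t_0]$, there is a number $\ell(\Phi)$ such that, as $t\to0$,
$$\|\Phi(t)/a(t)-\ell(\Phi)\phi_t\|\le Ct\,\|\Phi(t_0)\|,\qquad|\ell(\Phi)|\le C\|\Phi(t_0)\|.$$
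The constant is locally uniform in $s$.

*Proof.* Choose $\chi=0$ near the support of $\phi_t$. Write $e^{\mu\chi}\Phi/a=\alpha\phi_t+f^\perp$ with $f^\perp\perp\phi_t$, and put $p=\|f^\perp\|$.

Use the time $\tau=1/t$, in which $\|\partial_\tau\phi_t\|=O(1/\tau)$ and $\partial_\tau\phi_t\perp\phi_t$. By (4.1)–(4.3), for large $\tau$,
$$|\partial_\tau\alpha|\le Cp/\tau+Ce^{-c\tau}|\alpha|,\qquad\partial_\tau p^2\le-cp^2+C|\alpha|p/\tau .$$
Hence $\partial_\tau(|\alpha|^2+p^2)\le C\tau^{-2}|\alpha|^2$, so $\alpha$ and $p$ are bounded. The second inequality now gives $p=O(1/\tau)$. The first then gives $\partial_\tau\alpha=O(\tau^{-2})$. ∎

By duality, Lemma 7 shows that
$$\Psi^{(s)}(t)=\lim_{\varepsilon\to0}\mathcal U_s(t,\varepsilon)\,\phi_\varepsilon/a(\varepsilon)$$
exists in $L^2$, locally uniformly in $s$. It is a forward solution, entire and $2$-periodic in $s$. For every backward solution $\Phi$ of class $-s$,
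$$\int\Psi^{(s)}\Phi=\ell(\Phi).\tag{4.4}$$
The same duality gives a criterion for convergence to $\Psi^{(s)}$:
$$a(\varepsilon)\|f_\varepsilon\|=O(1),\quad a(\varepsilon)\!\int f_\varepsilon\phi_\varepsilon\to c
\quad\Longrightarrow\quad\mathcal U_s(t,\varepsilon)f_\varepsilon\to c\,\Psi^{(s)}(t).\tag{4.5}$$
Put $Y^{(s)}=(\vartheta(u)\theta(v))^{-k}\Psi^{(s)}$.

**Proposition 8.** For some $c_0>0$, we have $\widehat Y=c_0(Y^{(0)}+Y^{(1)})$.

*Proof.* We first show that, for separated pairs,
$$R(z,w)\to1\ \text{ as }|w|/|z|\to\infty,\qquad R(z,w)\to0\ \text{ as }|w|/|z|\to0.\tag{4.6}$$
By scaling and equicontinuity, we may fix $z$ and $\arg w$. By (S3), we may restrict to the event $\operatorname{dist}(w,\partial D_T)>\varepsilon|w|$. On this event, Koebe's theorem bounds $G_T(w)/G(w)$ by $C_\varepsilon(\sin\arg Z_T(w))^{2\nu}$, where $Z_T$ is the centred Loewner map.

As $w\to\infty$, the ratio $G_T(w)/G(w)$ tends to one almost surely. As $w\to0$ in $D_T$, the limit points of $Z_T(w)$ are real and nonzero, because $Z_T^{-1}$ is continuous on $\overline{\mathbb H}$ and sends $0$ to $z$. So the sine tends to zero. Bounded convergence proves (4.6).

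Next, $\widehat Y=\hat c^2\mathfrak n(t)R(z,w)(S_zS_w)^\nu$, where $S_z=\sin\arg z$. By conformal invariance of Brownian motion under $m(\xi)$, the Poisson kernel from $z$, normalized to have mass $\pi$, is
$$p(x)=\frac{\operatorname{Im}z}{|m-z|^2}\frac{dm}{dx}=2\omega\sum_{j\in\mathbb Z}\operatorname{sech}2\omega(x-2\pi j).$$
The kernel from $w$ is $p(x-\pi)$. It follows that
$$\frac{|w|}{|z|}=\frac{p(x_1)}{p(x_2)},\qquad S_zS_w\frac{|w|^2}{|z-w|^2}=\frac{p(x_1)p(x_2-\pi)}{\theta_2^4}.\tag{4.7}$$
For bounded $t$, (S2) now gives
$$\widehat Y\le C\,\mathfrak n(t)\,\theta_2^{-4\nu}\big[(p(x_1)p(x_2-\pi))^\nu+(p(x_1-\pi)p(x_2))^\nu\big].\tag{4.8}$$

Let $\widehat\Psi=(\vartheta\theta)^k\widehat Y$. Locally in $t$, (4.8) gives $\widehat\Psi=O(\sin^k(v/2))$. Interior parabolic estimates give $\nabla\widehat\Psi=O(\sin^{k-1}(v/2))$. Since $k>1/2$, the function $\widehat\Psi$ lies in the form domain.

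The asymptotics in §2.2 show that $a(t)\mathfrak n(t)\omega^{k-1}$ has a positive limit as $t\to0$. Thus (4.8) shows that $a(t)\widehat\Psi(t)$ is bounded in $L^2((0,4\pi)\times(0,2\pi))$.

For fixed $X,Z$, (4.7) gives $|w|/|z|\to\infty$ and $S_zS_w\to\operatorname{sech}(X+Z)\operatorname{sech}(X-Z)$. By (4.6) and dominated convergence, there is $c_0>0$ such that
$$a(t)\int\widehat\Psi(u,v,t)\phi_t\to2c_0,\qquad a(t)\int\widehat\Psi(u+2\pi,v,t)\phi_t\to0 .$$
Apply (4.5) to the forward solutions $\widehat\Psi(u,v,t)\pm\widehat\Psi(u+2\pi,v,t)$, which have classes $0$ and $1$. ∎

**Lemma 9.** For every $s\in\mathbb C$, the function $Y^{(s)}$ solves (A).

*Proof.* By analyticity we may take $s\in\mathbb R\setminus2\mathbb Z$. At time $\varepsilon$, let $\psi$ be the top eigenfunction of $\partial_x^2+4gW(2x)$ with $\psi(x+\pi)=e^{i\pi s/2}\psi(x)$, normalized in $L^2(-\pi/2,\pi/2)$. One-dimensional localization, as in Lemma 6, gives
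$$\psi=c\sqrt\omega\operatorname{sech}^\nu(2\omega x)+o(1)\quad\text{in }L^2(-\pi/2,\pi/2),$$
after a choice of phase. Therefore
$$f_\varepsilon=a(\varepsilon)^{-1}\theta_3^{-2k}(\vartheta(u)\theta(v))^k\,\psi(x_1)\psi(x_2-\pi)$$
satisfies the hypothesis of (4.5) with a nonzero limit.

The product $\psi(x_1)\psi(x_2-\pi)$ solves $L_1Y=L_2Y$. Evolve its restriction to $v=\pi$ by (3.3), and extend by Lemma 4. Uniqueness for the forward equation shows that $(\vartheta\theta)^{-k}\mathcal U_s(t,\varepsilon)f_\varepsilon$ is a constant multiple of this extension. It thus solves (A). Now let $\varepsilon\to0$. ∎

## 5. Dual series and the expansion in blocks

Put $U=u+2it$, so that $e^{iU}=qe^{iu}$. We seek a backward solution
$$\Phi_s=q^{-(s^2+k^2)/4k}\,e_s\sum_{n\ge0}\sum_{l\ge-n}q^{2n}e^{ilU}\varphi_{l,n}(v),\qquad\varphi_{0,0}=\sin^k(v/2).\tag{5.1}$$

**Lemma 10.** The solution $\Phi_s$ exists for all $t>0$ and is holomorphic in $|\operatorname{Re}s|<k+1$. For each $r<1$ and $\varepsilon>0$ there are $C,N$ such that
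$$\|\varphi_{l,n}\|\le Cr^{-2n}\varpi_l,\qquad
\varpi_l=\begin{cases}(1+l)^N,&l\ge0,\\ r^{|l|},&l<0,\end{cases}\tag{5.2}$$
uniformly on $|\operatorname{Re}s|\le k+1-\varepsilon$ and locally uniformly in $k$.

*Proof.* Expand $V_t-V_\infty=\sum_{i\ge0,\,j\ge-i}q^{2i}(e^{iU})^jV_{j,i}(v)$, where the index $i$ in $q^{2i}$ and $V_{j,i}$ is an integer. The Fourier series of $W$ and $\wp$ show that $V_{j,i}$ is a polynomial in $\cos v$, and that $V_{0,0}=0$. They also show that $v_j=\sum_ir^{2i}\|V_{j,i}\|_\infty$ satisfies
$$v_j\le C(1+j)\quad(j\ge0),\qquad v_j\le C|j|r^{2|j|}\quad(j<0).$$

The operator $\Lambda=-\partial_v^2-V_\infty-k^2/4$ is nonnegative. On polynomials in $\cos v$ times $\sin^k(v/2)$, it is triangular with eigenvalues $m(m+k)$, $m\ge0$. The backward equation becomes
$$[2kn+l(l+s+k)+\Lambda]\varphi_{l,n}=\sum_{j,i}V_{j,i}\,\varphi_{l-j,n-i}.\tag{5.3}$$
Since $2n+l\ge|l|$, the scalar on the left has real part at least $c(l^2+n)$. So (5.3) can be solved by induction on $2n+l$.

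We have
$$\sum_jv_j\varpi_{l-j}\le(Cl^2/N^2+C_N)\varpi_l,$$
with $C$ independent of $N$. Indeed, after division by $\varpi_l$, the only contribution unbounded in $l$ is at most $C\sum_{0\le j\le l}(1+j)e^{-Nj/(1+l)}$.

Choose $N$ with $C/N^2<c/2$. The induction for (5.2) then closes for all but finitely many $(l,n)$. Those are absorbed in the constant. ∎

Define
$$\mathcal C(s)=\ell(\Phi_s),\qquad|\operatorname{Re}s|<k+1 .$$
By Lemmas 7 and 10, $\mathcal C$ is holomorphic in $s$ and continuous in $k$. It is even, by the symmetry $u\mapsto2\pi-u$.

**Proposition 11.** There is a holomorphic function $c$ on $\mathbb C\setminus\mathbb R$ such that, for each nonreal $s$ and all large $t$,
$$Y^{(s)}=\sum_{j\in\mathbb Z}c(s+2j)\,Y_{s+2j}.\tag{5.4}$$
On $|\operatorname{Re}s|<1$ we have $c(s)=c_1\mathcal C(s)$, where $c_1>0$ depends only on $k$.

*Proof.* By Lemmas 4 and 9, $Y^{(s)}(\cdot,\pi,t)$ solves (3.3). By Lemma 5, the operator
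$$e_{s+2j}\mapsto q^{-(s+2j)^2/4k}\,Y_{s+2j}(\cdot,\pi,t)$$
is $I+O(q)$ in the Wiener norm. It is therefore invertible at a sufficiently large time $t_0$.

Expand $Y^{(s)}(\cdot,\pi,t_0)$ using this operator. Uniqueness for (3.3) and (3.4) gives an expansion in the $Y_{s+2j}$ for all $t\ge t_0$. Its coefficients are unique and holomorphic in $s$. The periodicity of $Y^{(s)}$ in $s$ gives the form (5.4).

If $|\operatorname{Re}s|<1$, the terms with $j\ne0$ are $o(|q^{s^2/4k}|)$ as $q\to0$. Pair with $\Phi_{-s}$, and use (4.4) together with $\theta(v)\sim2q^{1/4}\sin(v/2)$. This gives
$$\mathcal C(s)=c(s)\,2^{k+1}\pi\int_0^{2\pi}\sin^{2k}(v/2)\,dv.\qquad∎$$

## 6. The structure constants

### 6.1 A reflection identity

**Proposition 12.** For $|\operatorname{Re}\lambda|<1/2$,
$$\frac{\mathcal C(2\lambda-k)}{A(2\lambda-k)}=\frac{\mathcal C(-2\lambda-k)}{A(-2\lambda-k)}.$$

*Proof.* By continuity we may assume that $k$ is irrational and $\lambda$ is nonreal. We continue the dual series in $u$ to the poles of the potential, and compare their singular parts there.

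By (5.2), the function
$$F_\lambda(U,v,t)=q^{-k/4}e^{ik(U-\pi)/2}\,\Phi_{2\lambda-k}(U-2it,v,t)=q^{-\lambda^2/k-k/4}\sum_{n\ge0}q^{2n}F_{n,\lambda}(U,v)\tag{6.1}$$
is holomorphic for $0<\operatorname{Im}U<4t$. Here $F_{n,\lambda}=e^{i\lambda(U-\pi)}\sum_le^{ilU}\varphi_{l,n}$. The polynomial bound in (5.2) shows that (6.1) also converges in distributions on $\operatorname{Im}U=0$, for every $t>0$.

In these variables the potential is
$$-k(k-1)(\wp(U)+\wp(v))-2g(\wp(U+v)+\wp(U-v)).$$
The recursion (5.3) therefore becomes
$$(2kn-\lambda^2-k^2/4-\mathsf H)F_{n,\lambda}=\sum_{j=1}^n\mathsf V_jF_{n-j,\lambda}.\tag{6.2}$$
Here each $\mathsf V_j$ is a symmetric polynomial in $\cos U$ and $\cos v$, and
$$\mathsf H=\Delta-\frac{k(k-1)}4\Big(\csc^2\frac U2+\csc^2\frac v2\Big)-\frac g2\Big(\csc^2\frac{U+v}2+\csc^2\frac{U-v}2\Big).$$

Near $(U,v)=(\pi,\pi)$, use the coordinates $\xi_1=(U-v)/2$ and $\xi_2=(U+v)/2-\pi$. Let $R_j$ be the reflection $\xi_j\mapsto-\xi_j$. For a distribution $f$ in real $(\xi_1,\xi_2)$, define
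$$\mathcal Rf=(R_1-e^{i\pi(\nu+1)})(R_2-e^{i\pi(\nu+1)})f,$$
restricted to a small open quadrant $\xi_1,\xi_2>0$. We will prove that
$$\mathcal R\Big[\frac{F_\lambda}{A(2\lambda-k)}-\frac{F_{-\lambda}}{A(-2\lambda-k)}\Big]=0,\tag{6.3}$$
and then let $t\to0$.

**Step 1: the term $n=0$.** Write $F_{0,\lambda}=(2\sin\frac U2\sin\frac v2)^kY$ and put $\varrho=\lambda+k/2$. Then $Y=e^{i\varrho(U-\pi)}(1+O(e^{iU}))$. It solves the trigonometric version of (B), obtained by the replacements
$$\eta,\zeta\mapsto\tfrac12\cot(\cdot/2),\qquad W\mapsto-\tfrac14\csc^2(\cdot/2),\qquad\tfrac k2\partial_t\mapsto k^2/4-\lambda^2 .$$
Lemma 4 and its proof hold for this version, for formal series in $e^{iU}$. By uniqueness in (5.3), $Y$ is the extension of the series solution of the trigonometric version of (3.3). In particular, $Y$ also solves the trigonometric version of (A).

Put $\sigma=\sin\frac{U-\pi}2$. The operator in this version of (3.3) sends $\sigma^p$ to
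$$\frac{(p-1)(p+2\nu)(p-2\nu-2)}{4(p-2)}\,\sigma^{p-2}+\Big(\lambda^2-\frac{(p+k)^2}4\Big)\sigma^p .$$
Solving the resulting two-term recursion gives
$$Y(U,\pi)=(-2i\sigma)^{-2\varrho}\,{}_3F_2\big(\varrho-\nu,\ \varrho+\tfrac12,\ \varrho+\nu+1;\ \varrho+1,\ 2\lambda+1;\ \sigma^{-2}\big).$$
The standard asymptotics of ${}_3F_2$ at $-\infty$ show that, as $-i\sigma\downarrow0$,
$$Y(U,\pi)\sim\frac{4^{-k}\Gamma(k)\Gamma(2k)}{\Gamma(k+\frac12)}\,A(2\lambda-k)\,(-i\sigma)^{-2\nu}.\tag{6.4}$$

In the coordinates $\xi_1,\xi_2$, the two equations for $Y$ read
$$\Big[\partial_j^2-\frac g{\sin^2\xi_j}-k\,\frac{\sin\xi_1\,\partial_1+\sin\xi_2\,\partial_2}{\cos\xi_1+\cos\xi_2}\Big]Y=\Big(\frac{k^2}4-\lambda^2\Big)Y,\qquad j=1,2 .$$
They form a first-order system for $(Y,\ \xi_1\partial_1Y,\ \xi_2\partial_2Y,\ \xi_1\xi_2\partial_1\partial_2Y)$ with logarithmic poles on the two axes. The exponents on each axis are $-\nu$ and $\nu+1$. Their difference $2k$ is not an integer, so the Frobenius method gives
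$$Y=\sum_{p,p'\in\{-\nu,\nu+1\}}c_{p,p'}(\lambda)\,\xi_1^p\xi_2^{p'}h_{p,p'}(\xi_1^2,\xi_2^2).$$
The functions $h_{p,p'}$ are holomorphic near zero. They are determined by the equations and by $h_{p,p'}(0)=1$, so they depend on $\lambda$ only through $\lambda^2$.

The prefactor $(2\sin\frac U2\sin\frac v2)^k=(\cos\xi_1+\cos\xi_2)^k$ is even in each $\xi_j$. Boundary values are taken from $\operatorname{Im}\xi_j>0$, so $R_j$ multiplies $\xi_j^p$ by $e^{i\pi p}$ on the quadrant. Thus $\mathcal R$ kills every term except the one with $p=p'=-\nu$. By (6.4), $c_{-\nu,-\nu}(\lambda)$ is a constant times $A(2\lambda-k)$. This proves the $n=0$ term of (6.3).

**Step 2: the terms $n\ge1$.** Let $\mathcal A$ be the algebra generated by $\mathsf H$ and the symmetric polynomials in $\cos U,\cos v$. Its elements commute with $R_1$ and $R_2$, and their coefficients are smooth near the origin off the axes. It therefore suffices to find $\mathcal D_n\in\mathcal A$, the same for both signs, with
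$$F_{n,\pm\lambda}=\mathcal D_nF_{0,\pm\lambda}.\tag{6.5}$$

We claim that for each $\mathcal D\in\mathcal A$ there is $M$ such that
$$\prod_{|j|\le M}\ \prod_{0\le m\le M}\big[\mathsf H+(\lambda+j)^2+(k/2+m)^2\big]\;\mathcal DF_{0,\lambda}=0.\tag{6.6}$$

To prove this, let $\Delta_0=(\sin\frac U2\sin\frac v2)^k(\cos v-\cos U)^{\nu+1}$. We use the Jacobi polynomials $P_{N,m}$ of type $BC_2$, indexed by $N\ge m\ge0$ [Ko, He]. They are symmetric polynomials in $\cos U,\cos v$, triangular in the dominance order and orthogonal for the weight $|\Delta_0|^2$. They satisfy
$$\mathsf H(\Delta_0P_{N,m})=-\big[(N+k/2+\nu+1)^2+(m+k/2)^2\big]\Delta_0P_{N,m}.$$
By triangularity and orthogonality, multiplication by a fixed symmetric polynomial changes the indices $(N,m)$ by bounded amounts.

The coefficients of the formal series $F_{0,\lambda}$ are rational in $\lambda$. Their denominators are products of factors $l(l+2\lambda)+m(m+k)$ with $l\ge1$ and $0\le m\le l$. At $\lambda=-(N+k/2+\nu+1)$, such a factor is an integer plus $k(m-3l)$, so it is nonzero.

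At these values of $\lambda$, uniqueness in the recursion shows that $F_{0,\lambda}$ is a multiple of $\Delta_0P_{N,0}$. Hence (6.6) holds there, with $M$ independent of $N$. By rationality, (6.6) holds identically in $\lambda$.

We now prove (6.5) by induction. By the induction hypothesis, the right side of (6.2) is $\mathcal DF_{0,\pm\lambda}$, with the same $\mathcal D$ for both signs. The polynomial in (6.6) is also the same for both signs. Its value at $\mathsf H=2kn-\lambda^2-k^2/4$ is a product of factors
$$2kn+j(j+2\lambda)+m(m+k),$$
all of which have positive real part. So (6.2) is solved by applying one polynomial in $\mathsf H$ to its right side, for both signs. The nonvanishing of the same factors makes the formal series solution unique. This proves (6.5), and hence (6.3).

**Step 3: the limit $t\to0$.** We need a uniform bound up to the poles. For fixed $s$, small $t$ and $0<\delta\le2t$, we claim that
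$$\|\Phi_s(\cdot\pm i(2t-\delta),\cdot,t)\|\le C(t/\delta)^Ca(t).\tag{6.7}$$

Put $\delta(t')=(\delta^2+t'-t)^{1/2}$. Let $t''\ge t$ be the first time at which $\delta(t'')=2t''$. Then $t''=t+O(t^2)$. For $t'\in[t,t'']$, consider the periodic function
$$f(t')=e^{-isu/2}\,\Phi_s\big(u\pm i(2t'-\delta(t')),v,t'\big).$$
By (2.4), it solves a backward heat equation with potential $V_\infty+O(\delta(t')^{-2})$ and a first-order term $O(\delta(t')^{-1})\partial_u$. Absorb the first-order term in $\|\partial_uf\|^2$, and use $\partial_v^2+V_\infty\le0$. This gives
$$-\partial_{t'}\|f\|^2\le C\delta(t')^{-2}\|f\|^2 .$$
Integrating, and using $\|f(t'')\|\le Ca(t'')\le Ca(t)$, proves (6.7).

Now consider
$$\frac{F_\lambda(\pi+X/\omega,\ \pi+Z/\omega,\ t)}{\omega\,a(t)}.$$
By Lemma 7, it converges on $\operatorname{Im}X=\pi/2$ to $\mathcal C(2\lambda-k)\,\phi(X-i\pi/2,Z)$. By (6.7) and Vitali's theorem, it converges throughout $0<\operatorname{Im}X<\pi$, as a holomorphic function with values in $L^2_{\rm loc}(dZ)$.

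The bound (6.7) is polynomial in $1/\operatorname{Im}X$, uniformly in $t$. So the boundary values on $\operatorname{Im}X=0$ converge in distributions. Up to a nonzero constant independent of $\lambda$, their limit is
$$\mathcal C(2\lambda-k)\,[\sinh(X+Z+i0)]^{-\nu}\,[\sinh(X-Z+i0)]^{-\nu}.$$
The operator $\mathcal R$ multiplies this by $(2\cos\pi\nu)^2\ne0$. Passing to the limit in (6.3) proves the proposition. ∎

### 6.2 Growth

**Lemma 13.** Uniformly for $|\operatorname{Re}s|\le k$, as $\mu=\operatorname{Im}s\to\pm\infty$,
$$\log|\mathcal C(s)|\le-(\pi\nu/k-o(1))\,|\mu| .$$

*Proof.* Fix $M>\pi\nu$ and $\varepsilon>0$, and put $t_1=M/|\mu|$. Lemma 10 gives $\|e^{\mu(u-\pi)/2}\Phi_s(1)\|\le Ce^{-\mu^2/2k}$. Apply (4.3) on $[t_1,1]$, with $\chi=(u-\pi)/2$ and $\mathcal Q_t(f)\le Ct^{-2}\|f\|^2$. We obtain
$$\log\|e^{\mu(u-\pi)/2}\Phi_s(t_1)\|\le-\frac{\mu^2t_1}{2k}+\frac C{t_1}.\tag{6.8}$$

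For $t\le t_1$ we use a weight that is flat across the wells. Choose a smooth odd function $h$ that vanishes near $0$ and satisfies $h(x+2\pi)=h(x)+2\pi$ and $0\le h'\le1+\varepsilon$. Put
$$\chi=\tfrac12h\big(\tfrac12h(u+v)+\tfrac12h(u-v)\big)-\tfrac\pi2 .$$
This weight has the following properties:

- $|\chi-(u-\pi)/2|\le C\varepsilon$.
- It vanishes near $(\pi,\pi)$ and is locally constant near the lines $u\in2\pi\mathbb Z$.
- $|\nabla\chi|^2\le(1+\varepsilon)^4/4$ everywhere, and half this bound holds near the diagonals.

Let $f=e^{\mu\chi}\Phi_s$ and $\mu'=(1+\varepsilon)^2|\mu|$. Apply Lemma 6 in (4.3), with a sufficiently fine partition. The bound in case 3 is the average of those in cases 1 and 4, up to $O(\omega)$. Hence
$$-\tfrac k2\partial_t\log\|f\|\le\max\{E(t)+C_\varepsilon,\ \mu'^2/4+C_\varepsilon\omega\}.$$
By (4.1), this gives
$$-\partial_t\log\frac{\|f\|}{a}\le C_\varepsilon+\frac1{2k}\Big(\mu'^2-\frac{\pi^2\nu^2}{t^2}+\frac{C_\varepsilon}t\Big)_+ .$$
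The integral of the right side over $(0,t_1)$ is at most
$$\frac1{2k}\Big(\mu'^2t_1-2\pi\nu\mu'+\frac{\pi^2\nu^2}{t_1}\Big)+O_{\varepsilon,M}(1).$$
Since $\|f(t)\|/a(t)\to|\mathcal C(s)|$, combining this with (6.8) gives
$$\log|\mathcal C(s)|\le\big(-\pi\nu/k+C/M+C\varepsilon M\big)|\mu|+O_{\varepsilon,M}(1).$$
Take $M$ large and then $\varepsilon$ small. ∎

**Proposition 14.** We have $\mathcal C(s)=\mathcal C(0)\,C(s)$.

*Proof.* The function $A$ is holomorphic and nonzero for $\operatorname{Re}s>-k-1$. On $\operatorname{Re}s\ge-k$, Stirling's formula gives
$$A(s)=c\,(s+2k)^{-2\nu}e^{h(s)},\qquad h=O(|s+2k|^{-1}),\quad h''=O(|s+2k|^{-3}).$$
So the product defining $C$ converges. It is even and meromorphic, with real zeros and poles, none of which lie in $|\operatorname{Re}s|<k+1$. By telescoping, $C(s)/A(s)$ is invariant under $s\mapsto-s-2k$.

Euler's product for the sine shows that, for $|\operatorname{Re}s|\le k$ and large $|\mu|$,
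$$|C(s)|=|\mu|^{O(1)}\,|\sin(\pi s/2k)|^{-2\nu}=e^{-\pi\nu|\mu|/k+O(\log|\mu|)}.$$

By Proposition 12 and evenness, $\mathcal C/C$ extends to an entire $2k$-periodic function. By Lemma 13, it is bounded by $e^{o(|\mu|)}$. All its nonconstant Fourier coefficients therefore vanish. Finally, $C(0)=1$. ∎

## 7. Proofs of the main results

**Proof of Theorem 1.** By Propositions 11 and 14, the function $c$ in (5.4) equals $c_1\mathcal C(0)C$ on $|\operatorname{Re}s|<1$, and hence in both half-planes.

The ratio
$$C(s+2k)/C(s)=A(-s-2k)/A(s)$$
is polynomially bounded on each strip $0<b\le|\operatorname{Im}s|\le b'$, by Stirling's formula and the reflection formula. Hence $|C(s)|\le e^{O((1+|s|)\log(2+|s|))}$ there.

By Lemma 5 and the Gaussian factor $q^{s^2/4k}$, the integrals in the theorem converge absolutely. For the same reason, the series (5.4) converges for every $t>0$ and is analytic in $t$. Its left side is also analytic in $t$. Therefore, for all $t>0$ and nonreal $s$,
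$$Y^{(s)}=c_1\mathcal C(0)\sum_{j\in\mathbb Z}C(s+2j)Y_{s+2j}.\tag{7.1}$$

The left side is entire and $2$-periodic in $s$. Integrate $Y^{(s)}\cot(\pi s)$ around the rectangle $-\frac12\le\operatorname{Re}s\le\frac32$, $|\operatorname{Im}s|\le b$. The vertical sides cancel, and (7.1) unfolds the horizontal sides into $\mathcal L$. Thus
$$Y^{(0)}+Y^{(1)}=c_1\mathcal C(0)\,\frac1{2i}\int_{\mathcal L}C(s)Y_s\cot(\pi s)\,ds .$$
With $\cot(\pi s/2)$ in place of $\cot(\pi s)$, the left side becomes $2Y^{(0)}$.

By Proposition 8, $\widehat G=c_0\Pi\,(Y^{(0)}+Y^{(1)})$ and $G=2c_0\Pi\,Y^{(0)}$. This proves both formulas, with $K_\kappa=c_0c_1\mathcal C(0)$.

The unordered integral, including its factor $1/2i$, tends to $2$ as $q\to0$, as shown below. Since $G>0$, it follows that $K_\kappa>0$. The normalization statement is (4.6). ∎

**Proof of Corollary 2.** By Lemma 5, discarding the terms $n\ge N$ of $Y_s$ changes either integral by $O(q^{N-b^2/4k})$. Each remaining integrand is meromorphic with a discrete set of real poles.

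Close the contour along $\operatorname{Re}s=\pm L$, avoiding these poles. This leaves the residues in $|s|<L$ and an error $O(q^{(L^2-b^2)/4k})$. Since $N$ and $L$ are arbitrary, we obtain the expansion to all orders.

Take $N=1$, $L=5/4$ and $b$ small, and recall that $k>1/2$. The ordered and unordered integrals, including the factor $1/2i$, are respectively
$$1+2C(1)q^{1/4k}\cos\tfrac{u-\pi}2+o(q^{1/4k})\qquad\text{and}\qquad2+o(q^{1/4k}).$$

As $w\to z$, we have $\sqrt q\sim\rho/4\sim|w-z|/(8\operatorname{Im}z)$. Up to $o(1)$, the coordinate $x$ becomes the angle at $z$ between hyperbolic rays, measured from the direction of $z-w$. This gives
$$(u-\pi)/2=\arg z-\arg(w-z)+o(1)\pmod{2\pi},$$
and the first assertion follows.

Finally, let $\kappa$ be irrational. Then $C(2)$ is finite and nonzero. By (1.1), the residue of $e_sY_{s,1}$ at $s=2$ is $4g(\cos v+\frac k{k+1})$. Since $\pi\cot(\pi s/2)\sim2/(s-2)$, the integrand has a double pole there. Differentiating $q^{s^2/4k}$ produces the logarithm, and $s=-2$ contributes the same amount. ∎

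**Remark (a check).** The left side of (7.1) is entire, so the poles on its right side must cancel. This was not used in computing $C$, and it can be tested directly. For irrational $k$, (1.1) gives
$$\operatorname*{Res}_{s=k-1}Y_{s,1}=\frac{3k^3}{k+1}\,e^{i(u-\pi)}.$$
Independently, the identity $C(k+\sigma)/C(k-\sigma)=A(-k-\sigma)/A(-k+\sigma)$ gives
$$\operatorname*{Res}_{s=k+1}C(s)=-\frac{3k^3}{k+1}\,C(k-1).$$
Since $(k-1)^2/4k+1=(k+1)^2/4k$, these two poles cancel in (7.1).
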